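\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Cay}{\mathrm{Cay}}

\title{A Negative Answer to Katznelson's Question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a set $S\subset\N$ which meets every Bohr set, although $\Z$ can be colored with finitely many colors so that no two integers of the same color differ by an element of $S$. Thus Bohr recurrence does not imply topological recurrence, and Katznelson's question has a negative answer. Our set meets every nil-Bohr set as well, which strengthens a theorem of Alweiss from three-term progressions to two-term progressions. We also give a counterexample to Katznelson's question in every infinite abelian group.
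\end{abstract}

\section{Introduction}

Katznelson's question asks whether rotations of tori account for every failure of recurrence in topological dynamics. It goes back to work of F{\o}lner \cite{folner} and Veech \cite{veech}, and it takes its name from \cite{katznelson}, where it is recast as a problem about coloring Cayley graphs. See \cite{gkr} for its history.

We begin with the two notions being compared. Write $\|x\|$ for the distance from $x$ to the nearest integer. If $H$ is an abelian group and $S\subset H\setminus\{0\}$, then $\Cay(H,S)$ is the graph on $H$ that joins $x$ to $x\pm s$ for all $s\in S$. We write $\chi$ for the chromatic number.

\begin{definition}[Bohr recurrence]
A \emph{Bohr set} in $H$ is a set $\{x:\|\xi_i(x)\|<\eps\text{ for }1\le i\le r\}$, where $\eps>0$ and $\xi_1,\dots,\xi_r:H\to\R/\Z$ are homomorphisms. A \emph{set of Bohr recurrence} is a set that meets every Bohr set.
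\end{definition}

\begin{definition}[Topological recurrence]
A set $S\subset H\setminus\{0\}$ is a \emph{set of topological recurrence} if $\chi(\Cay(H,S))=\infty$.
\end{definition}

For $S\subset\N$, this holds exactly when every continuous self-map $T$ of a compact metric space has a point $x$ with $\inf_{s\in S}d(T^sx,x)=0$; see \cite{katznelson,hkm}. A set that misses a Bohr set has a finite proper coloring, obtained by cutting a torus into small pieces. The question is about the converse.

\begin{question}[Katznelson's question]
Is every set of Bohr recurrence in $\N$ a set of topological recurrence?
\end{question}

There was some evidence for a positive answer. F{\o}lner \cite{folner} showed that the difference set of a dense set contains a Bohr set up to an error of density zero. Bohr recurrence implies recurrence in nilsystems, by Host, Kra, and Maass \cite{hkm}, and in certain towers of skew products, by Glasscock, Koutsogiannis, and Richter \cite{gkr}. Griesmer \cite{griesmer} proved further special cases. In the other direction, K\v{r}\'{\i}\v{z} \cite{kriz} found a set of Bohr recurrence whose Cayley graph has an independent set of positive density, but that graph has infinite chromatic number. Our first result answers the question.

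\begin{theorem}\label{thm:main}
There is a set $S\subset\N$ of Bohr recurrence with $\chi(\Cay(\Z,S))\le 2592$. In particular, $S$ is not a set of topological recurrence.
\end{theorem}

The closest earlier result concerns the higher-order version of the question, posed by Huang, Shao, and Ye \cite{hsy}.

\begin{definition}[Nil-Bohr recurrence]
Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Lambda$. A \emph{nil-Bohr set} is a set $\{n\in\Z:a^nx\in U\}$, where $a\in G$, $x\in G/\Lambda$, and $U$ is a neighborhood of $x$. A \emph{set of nil-Bohr recurrence} is a set that meets every nil-Bohr set.
\end{definition}

Every nilsystem embeds in one of this kind \cite[\S1.11]{leibman}, so these are the sets that are $Nil_d$-Bohr recurrent for every $d$ in the terminology of \cite{alweiss}. Alweiss \cite{alweiss} constructed a set $S$ of nil-Bohr recurrence and a finite coloring of $\N$ with no monochromatic progression $x,x+s,x+2s$ with $s\in S$. He conjectured that Katznelson's question also has a negative answer. Green \cite{green} gave a variant of the example, and his appendix shows that this variant \emph{is} a set of topological recurrence. We replace three terms by two, which is the fewest possible.

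\begin{theorem}\label{thm:nil}
There is a set $S\subset\N$ of nil-Bohr recurrence with $\chi(\Cay(\Z,S))\le 2592$.
\end{theorem}

Tori are nilmanifolds, so this contains Theorem~\ref{thm:main}. Katznelson's question has also been asked in other groups, notably in vector spaces over finite fields \cite{griesmer}. The same construction settles all of them.

\begin{theorem}\label{thm:groups}\leavevmode
\begin{enumerate}
\item For every prime $p$ and all $r,d\in\N$ there are $n$ and $S\subset\F_p^n\setminus\{0\}$ with $\chi(\Cay(\F_p^n,S))\le1296$, such that any $r$ polynomials of degree at most $d$ that vanish at $0$ have a common zero in $S$.
\item Every infinite abelian group contains a set of Bohr recurrence, not containing $0$, which is not a set of topological recurrence.
\end{enumerate}
\end{theorem}

We record two consequences. The first answers the question in the form considered by Veech. For the second, a set is \emph{$2$-large} if every $2$-coloring of $\N$ has arbitrarily long monochromatic progressions with common difference in the set. Alweiss and Farhangi \cite{af} showed that a $2$-large set can lose this property when more colors are allowed. In fact it can fail even for progressions of length two.

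\begin{corollary}
There is a set $A\subset\Z$ with bounded gaps such that $A-A$ contains no Bohr set, and indeed no nil-Bohr set. There is a $2$-large set which is not a set of topological recurrence.
\end{corollary}

\begin{proof}
Take $S$ from Theorem~\ref{thm:nil}. The proper $2592$-colorings of $\Cay(\Z,S)$ form a nonempty subshift, so one of them is uniformly recurrent. A nonempty color class $A$ of this coloring has bounded gaps, and $A-A$ misses $S$. Next, by \cite{af}, a piecewise syndetic set of nil-Bohr recurrence is $2$-large. This applies to the union of $S$ with the positive odd numbers, whose Cayley graph has chromatic number at most $2\cdot2592$.
\end{proof}

\section{Proof of Theorems \ref{thm:nil} and \ref{thm:groups}}

We first work in a finite group. Given $k$, we want a set that meets all Bohr sets of complexity at most $k$, and whose chromatic number is bounded independently of $k$.

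We start from a Hamming ball, as in K\v{r}\'{\i}\v{z}'s example \cite{kriz}. Its Cayley graph can be colored with four colors away from a small exceptional set. We then apply one operation, which we call \emph{extension}, twice. Extension preserves recurrence. The first extension produces arbitrarily many exceptional sets, with each vertex close to only a bounded number of them. The second uses this supply to color every vertex. Finally we move the finite examples to $\Z$ and combine them.

We write $[N]=\{1,\dots,N\}$ and $e(x)=e^{2\pi ix}$.

\subsection{Building the finite example}

Each group in this subsection comes with a decomposition $H=\bigoplus_{i\in\Omega}\Z/p_i$, where $\Omega$ is finite and the \emph{moduli} $p_i$ are primes. For $I\subset\Omega$, we regard $\Z^I$ as the subgroup of $\Z^\Omega$ supported on $I$. Only one property of Bohr sets will be needed, namely that any point can be moved into a Bohr set by altering a few fixed coordinates. We state it so that it also covers nil-Bohr sets and polynomials.

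\begin{definition}[Tests]\label{def:test}
Let $(X,\rho)$ be a metric space. A \emph{family of tests} is a collection of maps $g:\Z^\Omega\to X$, for all finite sets $\Omega$, which is closed under fixing some of the variables at integer values.

The family is \emph{$(k,Q,\eps)$-correctable} if for every test $g:\Z^\Omega\to X$ there is $I\subset\Omega$ with $|I|\le k$ such that, for every $v\in Q\Z^\Omega$, some $u\in\Z^I$ satisfies $\rho(g(v+u),g(0))<\eps$.

A set $S\subset\bigoplus_{i\in\Omega}\Z/p_i$ \emph{passes} the family with error $\delta$ if for every test $g:\Z^\Omega\to X$ there is $s\in\Z^\Omega$ which reduces to an element of $S$ and satisfies $\rho(g(s),g(0))<\delta$.
\end{definition}

For example, linear maps to $\F_2^k$ with the discrete metric are $(k,1,\eps)$-correctable: choose $I$ so that the corresponding basis vectors generate the image. This case, with all moduli equal to $2$, already contains the main idea.

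\begin{theorem}\label{thm:finite}
For every $k\in\N$ there is $L$ with the following property. Let $p_1,\dots,p_L$ be primes which are either all equal or all at least $4L$, and let $H=\bigoplus_{i\le L}\Z/p_i$. Then there is $S\subset H\setminus\{0\}$ such that
\begin{enumerate}
\item $\chi(\Cay(H,S))\le1296$;
\item $S$ passes, with error $3\eps$, every $(k,Q,\eps)$-correctable family for which $Q$ is coprime to $p_1\cdots p_L$.
\end{enumerate}
\end{theorem}

Fix $k$. The set $S$ is built from the following two definitions.

\begin{definition}[Hamming ball]
For $n>k$, the \emph{Hamming ball} in $\bigoplus_{i\le n}\Z/p_i$ is the set of $s$ such that $s_i=\lfloor p_i/2\rfloor$ for all but at most $k$ indices $i$.
\end{definition}

\begin{definition}[Extension]
Let $S_j\subset H_j\setminus\{0\}$ for $j\in[N]$. A \emph{label} is a set $J\subset[N]$ with $|J|<N/k$. Let $\LL$ be the set of labels, and take one new summand $\Z/p_J$ for each $J\in\LL$. The \emph{extension} of $S_1,\dots,S_N$ is the subset
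\[
\widehat S=\bigcup_{j\in[N]}\bigl\{(s,u):s\in S_j,\ u_J=1\text{ for every label }J\ni j\bigr\}
\]
of $\widehat H=(H_1\oplus\dots\oplus H_N)\oplus\bigoplus_{J\in\LL}\Z/p_J$. Here $S_j$ is placed in the $j$th summand, and $u_J$ is unrestricted when $j\notin J$.
\end{definition}

\begin{lemma}\label{lem:pass}
Fix a $(k,Q,\eps)$-correctable family, with $Q$ coprime to all the moduli. A Hamming ball passes it with error $\eps$. If $S_1,\dots,S_N$ pass it with error $\delta$, then their extension passes it with error $\delta+\eps$.
\end{lemma}

\begin{proof}
For the first claim, use Definition~\ref{def:test} with a vector $v\in Q\Z^n$ such that $v_i\equiv\lfloor p_i/2\rfloor\pmod{p_i}$ for all $i$.

For the second, let $g(x,z)$ be a test, where $z\in\Z^{\LL}$. Apply Definition~\ref{def:test} to $g(0,\cdot)$, with $v_J\equiv1\pmod{p_J}$ for all $J$. This gives a set $I$ of at most $k$ labels and a vector $z$ such that $\rho(g(0,z),g(0,0))<\eps$ and $z_J\equiv1\pmod{p_J}$ for all $J\notin I$. Since $k$ labels cannot cover $[N]$, some $j$ lies in no member of $I$. Fix $z$, and set the variables belonging to $H_i$ to zero for all $i\ne j$. What remains is a test for $S_j$, so some lift $s$ of an element of $S_j$ has $\rho(g(s,z),g(0,z))<\delta$. The vector $(s,z)$ reduces to an element of $\widehat S$.
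\end{proof}

\subsection{The coloring}

Write $\Gamma_j=\Cay(H_j,S_j)$ and $\widehat\Gamma=\Cay(\widehat H,\widehat S)$. Let $\Pi$ be the Cartesian product of the graphs $\Gamma_j$. Thus $xx'$ is an edge of $\Pi$ \emph{in direction $j$} if $x_jx_j'$ is an edge of $\Gamma_j$ and $x_i=x_i'$ for all $i\ne j$. For each prime $p$, fix a proper $3$-coloring $\tau$ of $\Cay(\Z/p,\{1\})$. Every edge $(x,v)(x',v')$ of $\widehat\Gamma$ lies over an edge $xx'$ of $\Pi$. If $j$ is its direction, then
\begin{equation}\label{eq:label}
\tau(v_J)\ne\tau(v'_J)\qquad\text{for every label }J\ni j.
\end{equation}
So we do not have to color $\Pi$ properly. We may leave an edge monochromatic, provided that its two ends agree on a label containing its direction.

For a set $Z$ of vertices of a graph $\Gamma$, let $\Gamma-Z$ be the graph induced on the complement of $Z$, and let $Z^+$ consist of $Z$ and all its neighbors.

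\begin{lemma}\label{lem:ball}
Let $\beta>0$, and let $n$ be sufficiently large in terms of $k$ and $\beta$. Let $\Gamma$ be the Cayley graph of a Hamming ball whose $n$ moduli are all equal or all at least $4n$. Then $\chi(\Gamma)\le3^{k+1}$. Moreover there are $m=2^n$ sets of vertices $E_1,\dots,E_m$ such that each $\Gamma-E_a$ is $4$-colorable and each vertex lies in at most $\beta m$ of the sets.
\end{lemma}

\begin{proof}
Put $h_i=\lfloor p_i/2\rfloor$. Each element $s$ of the ball has $s_i=h_i$ for some $i\le k+1$, and each graph $\Cay(\Z/p_i,\{h_i\})$ is $3$-colorable. The product of these $k+1$ colorings is therefore proper.

There is a complex number $\omega$ of modulus one, with argument in $[2\pi/3,\pi]$, such that $|e(h_i/p_i)-\omega|\le1/n$ for all $i$. Indeed we can take $\omega=e(h_1/p_1)$ if the moduli are equal, and $\omega=-1$ otherwise. For $a\in\{\pm1\}^n$, define
\[
t_a(x)=\sum_{i=1}^na_i\,e(x_i/p_i),\qquad E_a=\{x:|t_a(x)|\le4k+2\}.
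\]
For $s$ in the ball we have $|t_a(x+s)-\omega t_a(x)|\le2k+1$. Color $x\notin E_a$ by a quadrant containing $t_a(x)$. If $x$ and $x+s$ had the same color, then the angle between $t_a(x+s)$ and $\omega t_a(x)$ would be at least $\pi/6$. Their distance would then be at least $|t_a(x)|/2>2k+1$, a contradiction.

Now fix $x$. At least half of the numbers $e(x_i/p_i)$ have real part of size at least $1/2$, or at least half have imaginary part of size at least $1/2$. Erd\H{o}s's Littlewood--Offord inequality \cite{erdos} says that a sum of $\ell$ reals of size at least $1/2$, with independent uniform signs, lies in a given interval of length $R\ge1$ with probability $O(R/\sqrt\ell)$. Conditioning on the remaining signs, we see that $x\in E_a$ for an $O(k/\sqrt n)$ proportion of all $a$.
\end{proof}

From now on, fix $\beta=4^{-2k}$ and $n=n(k)$ as in Lemma~\ref{lem:ball}, and put
\[
D=m=2^n,\qquad q=3^{k+1}.
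\]
The point of the next lemma is that $D$ and $q$ do not depend on $B$.

\begin{lemma}[The first extension]\label{lem:first}
Let $B\in\N$, and suppose $N\ge2k$ and $2^N>B^{m+1}$. Let $\widehat\Gamma$ be the Cayley graph of an extension of $N$ Hamming balls as in Lemma~\ref{lem:ball}. Then $\chi(\widehat\Gamma)\le q$. Moreover there are sets of vertices $Z_1,\dots,Z_B$ such that each $\widehat\Gamma-Z_b$ is $24$-colorable and each vertex lies in at most $D$ of the sets $Z_b^+$.
\end{lemma}

\begin{proof}
The sum of proper colorings $\Gamma_j\to\Z/q$ is a proper coloring of $\Pi$, and it pulls back to $\widehat\Gamma$.

The next step is the usual random construction of a list-recoverable code. Choose independent uniform words $a^1,\dots,a^B\in[m]^N$. Given sets $P_1,\dots,P_N\subset[m]$, each of size at most $\beta m$, say that $b$ is \emph{hit} if $a^b_j\in P_j$ for at least $N/(2k)$ indices $j$. This has probability at most $2^N\beta^{N/(2k)}=2^{-N}$. The probability that some choice of the sets $P_j$ hits $m+1$ different values of $b$ is thus at most
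\[
2^{mN}B^{m+1}2^{-(m+1)N}<1.
\]
Fix words for which no choice does so.

Let $E_{j,a}$, for $a\in[m]$, be the sets that Lemma~\ref{lem:ball} provides in $\Gamma_j$. Define
\[
K_b(x)=\{j:x_j\in E_{j,a^b_j}\},\qquad Z_b=\{(x,v):|K_b(x)|\ge N/k\}.
\]
If $(x,v)\in Z_b^+$, then $|K_b(x)|\ge N/k-1\ge N/(2k)$, so $b$ is hit by the sets $P_j=\{a:x_j\in E_{j,a}\}$. This happens for at most $m=D$ values of $b$.

It remains to color $\widehat\Gamma-Z_b$. Let $c_j$ be a proper coloring of $\Gamma_j-E_{j,a^b_j}$ with values in $\Z/4$. If $(x,v)\notin Z_b$, then $K=K_b(x)$ is a label, and we give $(x,v)$ the color
\[
\Bigl(\ \sum_{j\notin K}c_j(x_j),\quad |K|\bmod2,\quad\tau(v_K)\Bigr).
\]
Consider an edge $(x,v)(x',v')$ in direction $j$. The sets $K_b(x)$ and $K_b(x')$ can differ only at $j$. If $j$ lies in neither, the first entry changes. If it lies in exactly one, the second entry changes. If it lies in both, then the two sets are equal, and the third entry changes by \eqref{eq:label}.
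\end{proof}

We now come to the main step. We read the coordinates of a vertex of $\Pi$ in order, and let the earlier coordinates decide which exceptional set to use for the next one. This is in the spirit of Lebesgue's brick tilings, in which each layer is shifted so that few bricks meet at a point. It assigns to each vertex a path in a tree. The difficulty is to detect the edges of $\Pi$ that change the path. For this we separate large branches from small ones, much as in a heavy path decomposition \cite{st}.

\begin{lemma}[The second extension]\label{lem:second}
Let $N=16k^2D$ and $B=(q+1)^N$. Suppose that each of $\Gamma_1,\dots,\Gamma_N$ has the properties in the conclusion of Lemma~\ref{lem:first} for this $B$. Then the Cayley graph of their extension has chromatic number at most $1296$.
\end{lemma}

\begin{proof}
We will define maps $f_1:\Pi\to\Z/24$, $f_2:\Pi\to\Z/2$ and $J_1,J_2,J_3:\Pi\to\LL$ such that, for every edge $xx'$ of $\Pi$ in direction $j$,
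\begin{equation}\label{eq:goal}
f_i(x)\ne f_i(x')\text{ for some }i,\qquad\text{or}\qquad j\in J_i(x)=J_i(x')\text{ for some }i.
\end{equation}
By \eqref{eq:label}, it will follow that
\[
(x,v)\mapsto\bigl(f_1(x),\,f_2(x),\,\tau(v_{J_1(x)}),\,\tau(v_{J_2(x)}),\,\tau(v_{J_3(x)})\bigr)
\]
is a proper coloring. It uses at most $24\cdot2\cdot3^3=1296$ colors.

\medskip\noindent\emph{The tree.}
A \emph{node} is a word $w$ of length $|w|\le N$ in the alphabet $\{0,1,\dots,q\}$. The root is the empty word, and the children of $w$ are obtained by appending one letter. Every word counts as a prefix of itself. For each $j\in[N]$, assign to the nodes $w$ of length $j-1$ distinct members $Z_w$ of the list of $B$ sets in $\Gamma_j$. Fix proper colorings $c_w:\Gamma_j-Z_w\to\Z/24$ and $\theta_j:\Gamma_j\to[q]$.

For $x\in\Pi$ and a node $w$ of length $j-1$, define the \emph{choice of $x$ at $w$} to be the child
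\[
\begin{cases}w0&\text{if }x_j\notin Z_w,\\ w\,\theta_j(x_j)&\text{if }x_j\in Z_w.\end{cases}
\]
Following these choices from the root gives the \emph{path} $w_0,w_1,\dots,w_N$ of $x$. Put
\[
f_1(x)=\sum_{j\,:\,x_j\notin Z_{w_{j-1}}}c_{w_{j-1}}(x_j).
\]

Let $xx'$ be an edge in direction $j$. The paths of $x$ and $x'$ agree up to the node $w=w_{j-1}$. Let $u$ and $u'$ be the choices of $x$ and $x'$ at $w$. Suppose that $u=u'$. Since $\theta_j$ is proper, neither $x_j$ nor $x_j'$ lies in $Z_w$. The two paths coincide, and exactly one term of $f_1$ changes, so \eqref{eq:goal} holds.

If $u\ne u'$, we say that the edge \emph{switches at $w$}. Then at least one of $x_j,x_j'$ lies in $Z_w$, so both lie in $Z_w^+$. Only switching edges remain to be treated.

\medskip\noindent\emph{Large and small nodes.}
Call a node $z$ with $|z|<N$ \emph{marked} for $x$ if $x_{|z|+1}\in Z_z^+$. There are at most $D$ marked nodes of each length, and so at most $ND$ in the whole tree. For any node $y$, let
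\[
C_x(y)=\{|z|+1:\ z\text{ is marked for }x\text{ and }y\text{ is a prefix of }z\}\subset[N].
\]
Set $M=8kD$, and note that $2ND/M=M/2$ and $M<N/k$. Call $y$ \emph{large} for $x$ if $|C_x(y)|\ge M$, and \emph{small} otherwise. Prefixes of large nodes are large, and nodes of length $N$ are small. Whether $i$ belongs to $C_x(y)$ depends only on $y$ and $x_i$. For an edge $xx'$ in direction $j$ that switches at $w$, this gives two facts.
\begin{itemize}
\item[(a)] If $|y|\ge j$, then $C_x(y)=C_{x'}(y)$, since both sets involve only coordinates after the $j$th.
\item[(b)] If $y$ is a prefix of $w$, then $j\in C_x(y)=C_{x'}(y)$, since $w$ is marked for both $x$ and $x'$.
\end{itemize}
In particular, $x$ and $x'$ agree about which prefixes of $w$ are large and which children of $w$ are large. Every switching edge falls under at least one of the following three cases.

\medskip\noindent\emph{Case 1: $u$ and $u'$ are both small.}
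For every vertex $x$, let $y(x)$ be the first small node on its path. Define
\[
J_1(x)=C_x(y(x)),\qquad J_2(x)=\{|y(x)|\}\cap[N].
\]
Both are labels. If $w$ is small, then by (b) the nodes $y(x)$ and $y(x')$ are the same prefix of $w$, and $j\in J_1(x)=J_1(x')$. If $w$ is large, then $y(x)=u$ and $y(x')=u'$, so $J_2(x)=J_2(x')=\{j\}$.

\medskip\noindent\emph{Case 2: $w$ has exactly one large child, and it is $u$ or $u'$.}
For every vertex $x$, walk down from the root by the following rule, where ``large'' means large for $x$. If the current node has no large child, stop. If the choice of $x$ at the current node is large, move to it. Otherwise move to the first large child, and count one \emph{correction}. Let $f_2(x)$ be the number of corrections modulo $2$.

Say that $u$ is the large child. Then all prefixes of $w$ are large for both $x$ and $x'$, so both walks reach $w$ with no correction. From $w$, both walks move to $u$, and only the walk of $x'$ makes a correction. From $u$ onward they are identical, by (a) and because the remaining choices do not involve the $j$th coordinate. Hence $f_2(x)\ne f_2(x')$.

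\medskip\noindent\emph{Case 3: $w$ has at least two large children.}
Consider the spanning subgraph of $\Pi$ formed by all edges that fall under this case. For every vertex $x$, let $J_3(x)$ be the set of directions of the edges in its connected component. Then $j\in J_3(x)=J_3(x')$, and we only need to check that $J_3(x)$ is always a label.

Fix $x$, and let $T$ be the set of nodes $y$ with $|C_x(y)|\ge M/2$. This set is closed under taking prefixes. Each leaf of $T$ is a prefix of at least $M/2$ marked nodes, and different leaves account for different marked nodes. So $T$ has at most $2ND/M=M/2$ leaves, and hence at most $M/2$ nodes with two or more children in $T$. Let $J$ be the set of numbers $|z|+1$ as $z$ ranges over these branching nodes. Then $|J|\le M/2$.

Suppose that $\tilde x$ agrees with $x$ in all coordinates outside $J$. If $y$ is large for $\tilde x$, then
\[
|C_x(y)|\ge|C_{\tilde x}(y)|-|J|\ge M/2,
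\]
so $y\in T$. Therefore every Case 3 edge at $\tilde x$ switches at a branching node of $T$. Its direction lies in $J$, so its other end also agrees with $x$ outside $J$. By induction on the distance from $x$, the whole component uses only directions in $J$. Thus $|J_3(x)|\le M/2<N/k$. This completes the proof of \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The number $k$ determines $n$, $D$ and $q$. Put $N_2=16k^2D$ and $B=(q+1)^{N_2}$, and then choose $N_1\ge2k$ with $2^{N_1}>B^{m+1}$. Form $N_2$ sets, each an extension of $N_1$ Hamming balls, and let $S$ be the extension of these $N_2$ sets. The total number $L\ge n$ of cyclic summands depends only on $k$, and we use $p_1,\dots,p_L$ as the moduli. Lemmas~\ref{lem:first} and~\ref{lem:second} give the coloring. Lemma~\ref{lem:pass}, applied at each of the three stages, gives the error $3\eps$.
\end{proof}

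\subsection{Nil-Bohr sets}

We next check that nilmanifolds give correctable families. We use the language of Green and Tao \cite{gt}. A \emph{filtered nilmanifold} is a space $X=G/\Lambda$ as in the introduction, with a fixed metric $\rho$ and closed connected subgroups
\[
G=G_0=G_1\supset G_2\supset\dots\supset G_{d+1}=\{1\},
\]
such that $[G_i,G_j]\subset G_{i+j}$ and $\Lambda\cap G_i$ is cocompact in $G_i$. The lower central series is an example. A map $g:\Z^\Omega\to G$ is \emph{polynomial} if $\partial_{h_1}\cdots\partial_{h_i}g$ always takes values in $G_i$, where $\partial_hg(n)=g(n+h)g(n)^{-1}$. Polynomial maps form a group under pointwise multiplication \cite[\S6]{gt}. They are preserved by integer affine substitutions, and they include the sequences $n\mapsto a^nb$. The maps $n\mapsto g(n)\Lambda$ with $g$ polynomial therefore form a family of tests, which we call the \emph{polynomial tests} on $X$.

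A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Lambda)\subset\Z$. If $g$ is polynomial, then $\eta\circ g$ is an ordinary real polynomial of degree at most $d$.

\begin{theorem}[Green--Tao, corollary]\label{thm:gt}
For every filtered nilmanifold $X$ and every $\eps>0$ there is a finite set $\mathcal H$ of nonzero horizontal characters with the following property. If $g:\Z\to G$ is polynomial and $\eta\circ g$ is nonconstant modulo $1$ for every $\eta\in\mathcal H$, then the sequence $g(n)\Lambda$ visits every open ball of radius $\eps$.
\end{theorem}

\begin{proof}
Theorem 2.9 of \cite{gt} provides, for each small $\delta>0$, a constant $C$ and a finite set $\mathcal H$ such that the following holds. If $(g(n)\Lambda)_{n\in[N]}$ is not $\delta$-equidistributed, then for some $\eta\in\mathcal H$ we have $\eta(g(n))=\sum_i\alpha_i\binom ni$ with $\|\alpha_i\|\le CN^{-i}$ for all $i\ge1$. A sequence that misses a ball of radius $\eps$ fails to be $\delta$-equidistributed for every $N$, for some $\delta=\delta(X,\eps)$. One $\eta$ then serves for infinitely many $N$, and so $\alpha_i\in\Z$ for all $i\ge1$.
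\end{proof}

Our tests have an unbounded number of variables. The following lemma lets us apply Theorem~\ref{thm:gt} along a line. Call a real polynomial $f$ \emph{$Q$-rational} if $Qf$ has integer coefficients.

\begin{lemma}\label{lem:line}
For all $d,r\in\N$ there is $Q_1\in\N$ with the following property. Let $f_1,\dots,f_r$ be real polynomials on $\Z^\Omega$ of degree at most $d$, with $f_i(0)=0$, none of which is $Q_1$-rational. Then there is $w\in\Z^\Omega$ with at most $dr$ nonzero coordinates such that, for all $i$ and all $v\in\Z^\Omega$, the map $t\mapsto f_i(v+tw)$ on $\Z$ is nonconstant modulo $1$.
\end{lemma}

\begin{proof}
By Newton interpolation, a polynomial of degree at most $d$ which takes integer values on $\{0,\dots,d\}^\ell$ is $d!$-rational. By Gallai's theorem \cite{grs}, there is $R=R(d,r)$ such that, for $\ell\le dr$, every $r$-coloring of $\Z^\ell$ has a monochromatic set $a+b\{0,\dots,d\}^\ell$ with $1\le b\le R$. Define $Q_{d+1}=1$ and $Q_e=(d!)^2(R!)^dQ_{e+1}$ for $1\le e\le d$.

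Let $f_{i,e}$ be the homogeneous part of $f_i$ of degree $e$. Since $f_i$ is not $Q_1$-rational, there is a largest $e=e_i$ for which $f_{i,e}$ is not $Q_e$-rational. Choose a monomial of $f_{i,e_i}$ that witnesses this. Let $I$ be the set of variables in the $r$ chosen monomials, so that $|I|\le dr$. Let $\phi_i$ be the restriction of $d!\,Q_{e_i+1}f_{i,e_i}$ to $\Z^I$.

We claim that some $w\in\Z^I$ has $\phi_i(w)\notin\Z$ for all $i$. Otherwise Gallai's theorem gives an $i$ such that $\phi_i(a+bz)$ is an integer for all $z\in\{0,\dots,d\}^I$. The top-degree part of this polynomial in $z$ is $b^{e_i}\phi_i(z)$, so $\phi_i$ is $d!\,b^{e_i}$-rational. This contradicts the choice of the monomial.

The parts of $f_i$ of degree above $e_i$ are $Q_{e_i+1}$-rational. Hence the coefficient of $t^{e_i}$ in $f_i(v+tw)$ lies in $f_{i,e_i}(w)+Q_{e_i+1}^{-1}\Z$. If $f_i(v+tw)$ were constant modulo $1$, then $d!$ times this coefficient would be an integer, and we would have $\phi_i(w)\in\Z$.
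\end{proof}

\begin{theorem}\label{thm:correct}
For every filtered nilmanifold $X$ and every $\eps>0$ there are $k$ and $Q$ such that the polynomial tests on $X$ are $(k,Q,\eps)$-correctable.
\end{theorem}

\begin{proof}
Write $g(0)=a\lambda$, with $\lambda\in\Lambda$ and $a$ in a fixed compact subset of $G$. That compact set acts uniformly equicontinuously on $X$. Replacing $g$ by $a^{-1}g\lambda^{-1}$ and decreasing $\eps$, we may assume that $g(0)=1$.

We use induction on $\dim G$, the case of dimension zero being trivial. Take $\mathcal H$ from Theorem~\ref{thm:gt}, and $Q_1$ from Lemma~\ref{lem:line} with $r=|\mathcal H|$.

Suppose first that $\eta\circ g$ is not $Q_1$-rational for any $\eta\in\mathcal H$. Take $w$ from Lemma~\ref{lem:line}, and let $I$ be its support. For every $v$, Theorem~\ref{thm:gt} gives $t$ with $\rho(g(v+tw)\Lambda,\Lambda)<\eps$, as required.

Now suppose that $f=\eta\circ g$ is $Q_1$-rational for some $\eta\in\mathcal H$. Let $i$ be maximal with $\eta(G_i)\ne0$. Then $f$ has degree at most $i$. Fix $\lambda_\eta\in\Lambda\cap G_i$ with $\eta(\lambda_\eta)\ne0$, and define
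\[
\gamma(n)=\lambda_\eta^{\,f(n)/\eta(\lambda_\eta)},\qquad Q_\eta=Q_1|\eta(\lambda_\eta)|.
\]
The map $\gamma$ is polynomial, and $\eta\circ\gamma=f$. Since $f(0)=0$, we have $\gamma(n)\in\Lambda$ for all $n\in Q_\eta\Z^\Omega$. Therefore
\[
g'(n)=g(Q_\eta n)\gamma(Q_\eta n)^{-1}
\]
takes values in $G'=\ker\eta$, and it satisfies $g'(0)=1$ and $g'(n)\Lambda=g(Q_\eta n)\Lambda$. The subgroups $G'\cap G_j$ make $X_\eta=G'/(G'\cap\Lambda)$ a filtered nilmanifold of smaller dimension, and $g'$ is polynomial for this filtration. The natural map $X_\eta\to X$ is continuous. By induction there are $k_\eta$ and $Q_\eta'$, depending only on $X$, $\eps$ and $\eta$, and a set $I$ of at most $k_\eta$ variables, such that each $v\in Q'_\eta\Z^\Omega$ has some $u\in\Z^I$ with $\rho(g'(v+u)\Lambda,\Lambda)<\eps$. The same $I$ then corrects $g$ at every vector of $Q_\eta Q_\eta'\Z^\Omega$.

We finish by taking $k=\max(dr,\max_\eta k_\eta)$ and $Q=\prod_{\eta\in\mathcal H}Q_\eta Q_\eta'$.
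\end{proof}

\subsection{Projecting to $\Z$}

Say that $S\subset\N$ is \emph{$(X,\eps)$-recurrent} if for every polynomial $g:\Z\to G$ there is $s\in S$ with $\rho(g(s)\Lambda,g(0)\Lambda)<\eps$. This property is preserved when $S$ is dilated by a positive integer.

\begin{lemma}\label{lem:Z}
For every filtered nilmanifold $X$ and every $\eps>0$ there is a finite $(X,\eps)$-recurrent set $S\subset\N$ such that $\Cay(\Z,S)$ has a periodic proper coloring with $1296$ colors.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:correct} to $X\times X$, with the maximum metric and with $\eps/3$ in place of $\eps$. With the resulting $k$ and $Q$, apply Theorem~\ref{thm:finite} to distinct primes larger than $Q$ and $4L$. This gives a set $S_0\subset\bigoplus_i\Z/p_i\cong\Z/P$, where $P=\prod_i p_i$. Let $S'$ be the set of positive integers whose residue lies in $S_0\cup-S_0$. The coloring of $\Z/P$ pulls back to a periodic proper coloring of $\Cay(\Z,S')$.

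Choose a homomorphism $\pi:\Z^L\to\Z$ that lifts the isomorphism with $\Z/P$. Given $g$, use the test $n\mapsto(g(\pi(n))\Lambda,\,g(-\pi(n))\Lambda)$. We obtain an integer $s$ with residue in $S_0$ such that $g(s)\Lambda$ and $g(-s)\Lambda$ are both within $\eps$ of $g(0)\Lambda$. As $|s|\in S'$, the set $S'$ is $(X,\eps)$-recurrent.

We pass to a finite subset by a compactness argument like those in \cite{alweiss,green}. The polynomial sequences are exactly the products $g(n)=g_0g_1^{\binom n1}\cdots g_d^{\binom nd}$ with $g_i\in G_i$; see \cite[Lemma A.1]{gt2}. Multiplying $g$ on the right by $\lambda^{\binom ni}$, with $\lambda\in\Lambda\cap G_i$, preserves the sequence $g(n)\Lambda$. It leaves $g_0,\dots,g_{i-1}$ unchanged and replaces $g_i$ by $g_i\lambda$. Doing this for $i=0,\dots,d$ in turn, we may confine $(g_0,\dots,g_d)$ to a fixed compact set. For each $s\in S'$, the inequality $\rho(g(s)\Lambda,g(0)\Lambda)<\eps$ defines an open subset of this compact set. These open sets cover it, so finitely many of them do.
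\end{proof}

We now combine these finite sets at widely separated scales. That finite examples can be combined into one is an observation of Katznelson \cite{katznelson}. We give a version with an explicit loss. Recording the parity of the number of boundaries crossed is a device from the colorings of Gao and Jackson \cite{gj}.

\begin{lemma}\label{lem:glue}
Let $S_1,S_2,\dots$ be a finite or infinite sequence of finite nonempty subsets of $\N$, and suppose that $\Cay(\Z,S_i)$ has a proper $c$-coloring of period $P_i$. Let $b\ge2$, and let $Q_1,Q_2,\dots$ be positive multiples of $b$ such that
\[
bP_iQ_i\mid Q_{i+1},\qquad Q_{i+1}>2bQ_i\max S_i.
\]
Then $\chi\bigl(\Cay(\Z,\bigcup_i2Q_iS_i)\bigr)\le2c$.
\end{lemma}

\begin{proof}
Let $\kappa_i:\Z\to\Z/c$ be the given colorings, normalized so that $\kappa_i(0)=0$. Put $r_i(n)=\lfloor n/Q_i+1/b\rfloor$. For fixed $n$, this vanishes for all large $i$. Give $n$ the color
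\[
\Bigl(\ \sum_i\kappa_i\bigl(\lfloor r_i(n)/2\rfloor\bigr),\quad\sum_ir_i(n)\bmod2\Bigr).
\]
Replace $n$ by $n+s$, where $s=2Q_\ell\sigma$ and $\sigma\in S_\ell$. For $i<\ell$, the number $r_i$ increases by a multiple of $2P_i$, which affects neither sum. The number $r_\ell$ increases by $2\sigma$, which changes the $\ell$th term of the first sum and does not affect the second.

The function $r_i$ increases by $1$ from $t-1$ to $t$ when $t\equiv-Q_i/b\pmod{Q_i}$, and it is otherwise constant. These jump points are different for different $i$, since the jump points of all later levels are multiples of $Q_i$. For $i>\ell$ they are multiples of $Q_{\ell+1}/b$, which exceeds $s$. Hence $(n,n+s]$ contains at most one jump point from all the levels $i>\ell$ together. If it contains none, the first sum changes. If it contains one, the second sum changes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
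Up to isomorphism there are only countably many pairs $(G,\Lambda)$, since $\Lambda$ is finitely presented and determines $G$ by Mal'cev's theorem. Give each $G/\Lambda$ its lower central series and a metric, and list all pairs $(X,1/t)$ with $t\in\N$. Let $S_i$ be the set that Lemma~\ref{lem:Z} provides for the $i$th pair. Choose $Q_i$ as in Lemma~\ref{lem:glue} with $b=2$, and put $S=\bigcup_i2Q_iS_i$. Then $\chi(\Cay(\Z,S))\le2592$, and $S$ is $(X,\eps)$-recurrent for every listed $X$ and every $\eps>0$. Since $n\mapsto a^na'$ is polynomial for all $a,a'\in G$, the set $S$ meets every nil-Bohr set.
\end{proof}

\subsection{Other groups}

We will need to change the period of a coloring.

\begin{lemma}\label{lem:cut}
If $S\subset[R]$ and $P\ge2R$, then $\chi(\Cay(\Z/P,S))\le2\chi(\Cay(\Z,S))$.
\end{lemma}

\begin{proof}
Color $n\in\{0,\dots,P-1\}$ by its color in $\Z$, together with a bit recording whether $n<R$. An edge from $n$ to $n+s$ that wraps around has $n\ge R$ and $n+s-P<R$.
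\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
For the first part, give $X=\F_p^r$ the discrete metric. As tests, take reduction modulo $p$ followed by an $r$-tuple $g=(f_1,\dots,f_r)$ of polynomials of degree at most $d$. We use the standard maximal monomial argument. The indicator function of $\{x:g(x)=g(0)\}$ is
\[
\prod_{i=1}^r\bigl(1-(f_i(x)-f_i(0))^{p-1}\bigr).
\]
It is nonzero at $0$ and has degree at most $k=(p-1)rd$. Reduce it so that each variable has degree less than $p$, and let $I$ be the set of variables in a monomial of maximal degree. However we fix the variables outside $I$, that monomial keeps its coefficient, so the function is nonzero for some values of the variables in $I$. The family is therefore $(k,1,1/3)$-correctable. Now apply Theorem~\ref{thm:finite} with all moduli equal to $p$.

For the second part, note that a counterexample in a subgroup is a counterexample in the whole group. Indeed Bohr sets restrict to Bohr sets, and the larger Cayley graph is a disjoint union of copies of the smaller one. An infinite abelian group contains $\Z$, an infinite direct sum of groups of prime order, or a Pr\"ufer group $\Z[1/p]/\Z$; see \cite[\S25]{fuchs}. The group $\Z$ is covered by Theorem~\ref{thm:main}.

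In an infinite direct sum, we may assume that the primes are all equal or all distinct. Choose disjoint finite sets of summands, forming subgroups $H_1,H_2,\dots$, and sets $S_r\subset H_r$ such that $\chi(\Cay(H_r,S_r))\le1296$ and any $r$ characters are all within $1/r$ of zero at some element of $S_r$. For equal primes, such sets come from the first part with $d=1$. For distinct primes, they come from Theorems~\ref{thm:finite} and~\ref{thm:correct} with $X=(\R/\Z)^r$. The union of the $S_r$ is a set of Bohr recurrence. Take the colorings to have values in $\Z/1296$ and to vanish at $0$. Their sum is then a proper coloring of $\Cay(\bigoplus_rH_r,\bigcup_rS_r)$.

Finally consider $\Z[1/p]/\Z$. Let $S_i\subset\N$ be the set from Lemma~\ref{lem:Z} for $X=(\R/\Z)^i$, with the maximum metric, and $\eps=1/i$. By Lemma~\ref{lem:cut}, it has a proper $2592$-coloring whose period $P_i$ is a power of $p$. Choose $0=m_0<m_1<\cdots$ such that $p^{m_i-m_{i-1}}$ is a multiple of $pP_i$ and exceeds $2p\max S_i$. Put $S=\bigcup_i2p^{-m_i}S_i$. A character composed with $n\mapsto2p^{-m_i}n$ is a character of $\Z$, so $S$ is a set of Bohr recurrence.

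The first $\ell$ pieces of $S$ lie in the cyclic subgroup of order $P=p^{m_\ell+1}$. There they are represented by the sets of integers $2Q_iS_i$, where $Q_i=p^{m_\ell+1-m_i}$, and all these integers are less than $P/2$. Apply Lemma~\ref{lem:glue} with $b=p$ to $S_\ell,\dots,S_1$ in this order, and then apply Lemma~\ref{lem:cut}. This shows that every finite subgraph of $\Cay(\Z[1/p]/\Z,S)$ can be colored with $4\cdot2592$ colors. By compactness, so can the whole graph.
\end{proof}

\section{Concluding Remarks and Open Questions}

Section 3 of \cite{alweiss} poses two finite versions of the higher-order question, one in $\F_p^n$ and one in cyclic groups of prime order. Each asks whether a bounded coloring with no monochromatic $x,x+s,x+2s$ for $s\in S$ forces $S$ to be obstructed by a bounded number of quadratics. A proper coloring of the Cayley graph has no such progression, so both answers are negative. In $\F_p^n$ this is the first part of Theorem~\ref{thm:groups}. For cyclic groups, apply Lemma~\ref{lem:Z} to $(\R/\Z)^K$ with the filtration $G_1=G_2=\R^K$, $G_3=\{0\}$, and then apply Lemma~\ref{lem:cut} with $P$ any large prime.

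We have not found the optimal number of colors, and we made no effort to reduce $2592$. Katznelson's question is reported in \cite[Section 3]{alweiss} to have a positive answer for three colors, so the best one could hope for is four.

\begin{question}
Is there a set $S\subset\N$ of Bohr recurrence with $\chi(\Cay(\Z,S))=4$?
\end{question}

Our results concern Bohr sets centered at zero. For example, Theorem~\ref{thm:groups} partitions $\F_2^n$ into $1296$ sets $A_i$ such that no $A_i+A_i$ contains a \emph{subspace} of a prescribed codimension. It does not settle Problem 53 of Green's list \cite{problems}, which asks about arbitrary cosets. The reason is that an element of an extension is supported on just one of the groups $H_1,\dots,H_N$, and the coloring depends on this. The density analogue of the following question has a positive answer, due to Griesmer \cite{dense}.

\begin{question}
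Is there a set $S\subset\N$ which meets every translate of every Bohr set, but which is not a set of topological recurrence?
\end{question}

\end{document}
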